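\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\F{\mathbb{F}}
\def\O{\mathcal{O}}
\def\J{\mathcal{J}}
\def\A{\mathrm{A}}
\def\SS{\mathrm{S}}
\def\PSL{\mathrm{PSL}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\Aut{\mathrm{Aut}}
\def\Bir{\mathrm{Bir}}
\def\Cr{\mathrm{Cr}}
\def\rk{\mathrm{rk}}
\def\dv{\mathrm{div}}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{Finite simple subgroups of Cremona groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{We work over $\C$. By a simple group we mean a finite
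non-abelian simple group. A singular variety is called rationally
connected if its smooth projective models are. For multiplier ideals
and log canonical thresholds we follow \cite[Chapter~9]{La04}.}

\begin{document}

\begin{abstract}
We prove that for large $n$ the largest finite non-abelian simple
group acting faithfully on an $n$-dimensional rationally connected
variety is an alternating group of degree $(1+o(1))n$, and that all
non-alternating ones have order at most exponential in $n$. This gives
the asymptotically sharp bound for symmetric groups acting on Fano
varieties, a problem raised by Esser, Ji and Moraga.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

By a classical theorem of Jordan, a finite subgroup of $\GL_n(\C)$ has
a normal abelian subgroup whose index is bounded in terms of $n$. In
small dimensions the extremal groups are exceptional, like the binary
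icosahedral group. In large dimensions the picture is uniform: Collins
showed in~\cite{Co07} that for $n\ge 71$ the best bound is $(n+1)!$,
which is attained by the symmetric group $\SS_{n+1}$.

The Cremona group $\Cr_n(\C)$ of birational selfmaps of $\P^n$ is a
non-linear analogue of $\GL_n(\C)$. Serre asked to what extent its
finite subgroups behave like linear ones (see~\cite{Se09}). The natural
setting for this question is the class of groups $\Bir(X)$ with $X$
rationally connected, and the first case to understand is that of
simple subgroups. For $n=2$ these are $\A_5$, $\A_6$ and
$\PSL_2(\F_7)$ (see~\cite{DI09}). For $n=3$ they were classified by
Prokhorov in~\cite{Pr12}. In every dimension there are finitely many of
them, by the work of Prokhorov and Shramov~\cite{PS16} and
Birkar~\cite{Bi21}. That proof goes through the boundedness of Fano
varieties, and it does not tell how large the groups can be.

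The alternating group $\A_{n+2}$ acts on $\P^n$. Non-linear actions do
slightly better.

\begin{example}[{see~\cite{EJM}}]
\label{example:Fermat}
Let $X\subset\P^{m-1}$ be given by the vanishing of the first $k$ power
sums of the coordinates, where $k\le m-2$. Then $X$ is smooth of
dimension $m-1-k$, and it is a Fano variety if $k(k+1)/2<m$. This gives
Fano varieties of dimension $n$ with a faithful action of $\SS_m$ for
$m=n+\sqrt{2n}+O(1)$.
\end{example}

Esser, Ji and Moraga posed in~\cite{EJM} the problem of finding the
largest number $m(n)$ such that $\SS_{m(n)}$ acts faithfully on an
$n$-dimensional Fano variety with Kawamata log terminal singularities.
They expect the optimal examples to be weighted complete intersections,
and they proved that for quasismooth ones the answer is asymptotic
to~$n$. In general they obtained the bound $m(n)\le(1+o(1))n^2$ from a
result of J.\,Xu on $p$-groups (see~\cite{Xu20}). The best general
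bound that we know of comes from

\begin{theorem}[{Koll\'ar and Zhuang~\cite{KZ}}]
\label{theorem:KZ}
If an abelian $p$-group of rank $r$ acts faithfully on a rationally
connected variety of dimension $n$, then $r\le pn/(p-1)$. In
particular, one has $m(n)\le 4n+1$.
\end{theorem}

Further restrictions on $p$-subgroups can be found in~\cite{Ha26}.
However, knowing which $p$-groups can act is not enough for our
problem. For instance, a Sylow $2$-subgroup of $\SS_{4n}$ acts
faithfully on $(\P^1)^n$, and every Sylow subgroup of $\PSL_2(\F_p)$
acts faithfully on $\P^1$, however large the prime $p$ is. We take a
different route and prove

\begin{theorem}
\label{theorem:alternating}
For every $\epsilon>0$ there is $m_0$ with the following property. If
$m\ge m_0$ and $X$ is a rationally connected variety such that
$\A_m\subset\Bir(X)$, then $\dim(X)>(1-\epsilon)m$.
\end{theorem}

For an arbitrary simple group we have an explicit, although much
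rougher, estimate.

\begin{theorem}
\label{theorem:representation}
Let $X$ be a rationally connected variety of dimension $n$. Then every
simple subgroup of $\Bir(X)$ has a faithful linear representation of
dimension at most $2\cdot 17^n$.
\end{theorem}

For example, if $\PSL_2(\F_p)\subset\Cr_n(\C)$, then
$p\le 4\cdot17^n+1$. Neither of these two theorems relies on the
boundedness of Fano varieties or on the classification of simple
groups. With the help of the classification, we show that the
non-alternating groups are far too small to compete with $\A_{n+2}$.

\begin{theorem}
\label{theorem:Lie}
There is an absolute constant $C$ with the following property. If $X$
is a rationally connected variety of dimension $n$, and
$G\subset\Bir(X)$ is a simple group that is not alternating, then
$|G|\le C^n$.
\end{theorem}

Putting these results together, we identify the largest simple
subgroups of Cremona groups.

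\begin{corollary}
\label{corollary:largest}
For all large $n$, a simple subgroup of maximal order in $\Cr_n(\C)$ is
an alternating group. Its degree is $(1+o(1))n$, so its order is
$n^{(1+o(1))n}$. The same holds if the maximum is taken over all
rationally connected varieties of dimension $n$.
\end{corollary}

\begin{proof}
We have $\A_{n+2}\subset\PGL_{n+1}(\C)$, and $|\A_{n+2}|>C^n$ for large
$n$. Now apply Theorems~\ref{theorem:Lie}
and~\ref{theorem:alternating}.
\end{proof}

We also obtain the sharp form of \cite[Theorems~1 and~2]{EJM}.

\begin{corollary}
\label{corollary:EJM}
Let $m_{\mathrm{loc}}(n)$ be the largest degree of a symmetric group
acting faithfully on a germ of an $n$-dimensional Kawamata log terminal
singularity. Then
$$
\lim_{n\to\infty}\frac{m(n)}{n}=
\lim_{n\to\infty}\frac{m_{\mathrm{loc}}(n)}{n}=1.
$$
\end{corollary}

\begin{proof}
Linear actions give the lower bounds. Log Fano varieties are rationally
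connected by~\cite{Zh06}, so Theorem~\ref{theorem:alternating} bounds
$m(n)$. If $\SS_m$ acts on a Kawamata log terminal germ, then the germ
has an equivariant plt blow up (see the proof of
\cite[Theorem~2]{EJM}). Its exceptional divisor is a log Fano variety
of dimension $n-1$, and the subgroup fixing this divisor pointwise is
cyclic. Hence $\A_m$ acts on it faithfully for $m\ge5$, and
Theorem~\ref{theorem:alternating} applies again.
\end{proof}

\begin{remark}
Our method does not reach the second term $\sqrt{2n}$ suggested by
Example~\ref{example:Fermat}, so the exact value of $m(n)$ remains
unknown. We also do not claim that the exponential bounds in
Theorems~\ref{theorem:representation} and~\ref{theorem:Lie} are close
to the truth.
\end{remark}

All three theorems follow from one estimate for the anticanonical ring
of a Fano variety of the smallest dimension on which a given simple
group acts (see Theorem~\ref{theorem:key}). Roughly speaking, it says
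that the number of conditions imposed by a general orbit grows with the
degree no faster than a polynomial of degree $n$. To prove it, we
attach to a general point a minimal center of log canonical
singularities. Either this center contains the whole orbit, or it is a
point and Nadel vanishing applies. In the opposite direction, we show
that an action of $\SS_m$ on any field forces growth of degree almost
$m$ over a long initial range (see Theorem~\ref{theorem:growth}).

Several of our tools are borrowed. Minimal centers are due to
Kawamata~\cite{Ka97}. Our threshold is a truncated version of the
invariant of Fujita and Odaka (see \cite{FO18}, \cite{BJ20}). The
uniqueness of its minimal center is modelled on a theorem of
Zhuang~\cite{Zh21}, and we use the summation formula for multiplier
ideals in the same way as Xu and Zhuang do in~\cite{XZ21}. Fibrations
formed by extremal subvarieties through general points appear in the
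work of Hwang and Keum~\cite{HK03}. Counting sections by adding a
disjoint auxiliary center and applying Nadel vanishing is a device used
in \cite{Na90} and~\cite[\S2]{CS14}.

\smallskip

The minimal centers are constructed in Section~\ref{section:centers}.
Section~\ref{section:rings} contains the main estimate and the proof of
Theorem~\ref{theorem:representation}. We deduce
Theorem~\ref{theorem:Lie} in Section~\ref{section:Lie}, and
Theorem~\ref{theorem:alternating} in Section~\ref{section:alternating}.

\section{Minimal centers}
\label{section:centers}

No group appears in this section. Let $X$ be a normal projective
variety of dimension $n\ge1$ such that $-K_X$ is an ample $\Q$-Cartier
divisor. Fix a positive integer $q$, put $V=H^0(\O_X(-qK_X))$, and fix
an integer $B$ with $2\le B\le\dim(V)$.

By a valuation we mean a positive rational multiple $v$ of
$\mathrm{ord}_E$, where $E$ is a prime divisor over the smooth locus
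of~$X$. Its center is regarded as a closed irreducible subvariety
of~$X$, and $A(v)$ denotes its log discrepancy. A basis of $V$ is
\emph{adapted} to $v$ if each of the subspaces
$\{s\in V\mid v(s)\ge c\}$ is spanned by a part of this basis. Any two
valuations have a common adapted basis, because any two filtrations of
a vector space split simultaneously (cf.~\cite{AZ22}).

Let $a_1(v)\le a_2(v)\le\ldots$ be the values of $v$ on an adapted
basis. Then
\begin{equation}
\label{equation:max-min}
a_i(v)=\max_{\mathrm{codim}(V')=i-1}\ \min_{s\in V'}v(s),
\end{equation}
where $V'$ runs through subspaces of $V$. Put
$S(v)=a_1(v)+\ldots+a_B(v)$. By~\eqref{equation:max-min}, every basis
$(s_i)$ of $V$ satisfies
\begin{equation}
\label{equation:basis}
S(v)\ge\min_{|I|=B}\sum_{i\in I}v(s_i),
\end{equation}
with equality if the basis is adapted to $v$.

\begin{definition}
For a smooth point $x\in X$, put $\delta_x=\inf A(v)/S(v)$, where $v$
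runs through the valuations with $S(v)>0$ whose center contains $x$.
Such a valuation \emph{computes} $\delta_x$ if it attains the infimum.
\end{definition}

The number $\delta_x$ is finite, since $B\ge2$ gives
$S(\mathrm{ord}_x)>0$.

\begin{lemma}
\label{lemma:existence}
The number $\delta_x$ is positive and rational, and some valuation
computes it.
\end{lemma}

\begin{proof}
Consider a flag $V=V_1\supset\ldots\supset V_B$ with
$\mathrm{codim}(V_i)=i-1$. Let $\mathfrak{b}$ be the product of the
base ideals of $V_1,\ldots,V_B$ on the smooth locus of $X$.
By~\eqref{equation:max-min}, we have $v(\mathfrak{b})\le S(v)$, and for
each $v$ equality holds for a suitable flag. Thus $\delta_x$ is the
infimum of the thresholds $\mathrm{lct}_x(\mathfrak{b})$ over all
flags. The ideals $\mathfrak{b}$ form an algebraic family over the flag
variety. By generic log resolution and Noetherian induction, their
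thresholds at $x$ take finitely many values. Choose a flag with the
smallest threshold, and a divisor computing this threshold.
\end{proof}

\begin{lemma}
\label{lemma:intersection}
Let $v_1$ and $v_2$ compute $\delta_x$, and let $Z_1$ and $Z_2$ be
their centers. Then $\delta_x$ is computed by a valuation whose center
is contained in $Z_1\cap Z_2$.
\end{lemma}

\begin{proof}
We may assume that $v_1$ and $v_2$ take integer values. Put
$u=v_1+v_2$, and choose a basis $(s_i)$ adapted to both valuations. We
work on a smooth affine neighborhood of $x$ where $K_X$ is trivial, so
that the $s_i$ become regular functions. Let $f_1,\ldots,f_l$ be a list
made of those $s_i$ for which $u(s_i)>0$, and of non-zero generators of
the ideals of $Z_1$ and $Z_2$. All the numbers $u(f_k)$ are positive.
Let $M$ be their product, and put
$$
\mathfrak{c}=\Big(f_1^{M/u(f_1)},\ldots,f_l^{M/u(f_l)}\Big),
\qquad c=\frac{A(v_1)+A(v_2)}{M}.
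$$

By the summation formula (see \cite[Theorem~3.2]{Ta06} and
\cite[Corollary~2]{JM08}), the multiplier ideal $\J(\mathfrak{c}^c)$ is
the sum of the multiplier ideals $\J(\Delta)$ of the divisors
$$
\Delta=\sum_{k=1}^l\frac{c_kM}{u(f_k)}\dv(f_k),\qquad
c_k\ge0,\quad c_1+\ldots+c_l=c.
$$
For each of them we have $v_1(\Delta)+v_2(\Delta)=A(v_1)+A(v_2)$. Hence
$v_i(\Delta)\ge A(v_i)$ for some $i$, so that $\J(\Delta)$ is contained
in the maximal ideal $\mathfrak{m}_x$. Therefore
$\J(\mathfrak{c}^c)\subset\mathfrak{m}_x$, and there is a valuation $w$
whose center contains $x$ such that $A(w)\le c\,w(\mathfrak{c})$.

Rescale $w$ so that $w(\mathfrak{c})=M$. Then $A(w)\le A(v_1)+A(v_2)$,
and $w(f_k)\ge u(f_k)>0$ for every $k$. In particular, the center of
$w$ lies in $Z_1\cap Z_2$, and $w(s_i)\ge v_1(s_i)+v_2(s_i)$ for
all~$i$. Now \eqref{equation:basis} gives $S(w)\ge S(v_1)+S(v_2)$, so
$w$ computes $\delta_x$.
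\end{proof}

By Lemmas~\ref{lemma:existence} and~\ref{lemma:intersection}, among the
centers of the valuations computing $\delta_x$ there is one that is
contained in all the others. We denote it by $Z_x$.

\begin{lemma}
\label{lemma:isolated}
Suppose that $Z_x=\{x\}$, and let $c>Bq\delta_x$. Then there is an
effective $\Q$-divisor $\Delta\sim_{\Q}-c'K_X$ with $c'<c$ such that
$x$ is an isolated point of the zero locus of $\J(\Delta)$.
\end{lemma}

\begin{proof}
Let $v$ compute $\delta_x$ and have center $x$. Choose a flag with
$v(\mathfrak{b})=S(v)$ as in the proof of Lemma~\ref{lemma:existence}.
Then $\mathrm{lct}_x(\mathfrak{b})=\delta_x$. Take a small rational
$\alpha>0$, and put $\beta=\alpha v(\mathfrak{b})/v(\mathfrak{m}_x)$.
The ideal $\J(\mathfrak{b}^{\delta_x-\alpha}\mathfrak{m}_x^{\beta})$ is
trivial in a punctured neighborhood of $x$, and the valuation $v$ shows
that it is non-trivial at $x$. Fix $l$ such that $-lK_X$ is very ample.
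Replace each base ideal, and also $\mathfrak{m}_x$, by the average of
many general members of the corresponding linear system, using the
divisors in $|-lK_X|$ through $x$ in the last case. This does not
change the multiplier ideal (cf.~\cite[Proposition~9.2.26]{La04}), and
it gives a divisor with $c'=Bq(\delta_x-\alpha)+l\beta$. For small
$\alpha$ we have $c'<c$.
\end{proof}

\section{Anticanonical rings}
\label{section:rings}

Let $G$ be a simple group. Throughout this section, $n$ is the
\emph{smallest} dimension of a rationally connected variety whose group
of birational selfmaps contains $G$. Since $G$ is simple, every
birational action of $G$ on a rationally connected variety of smaller
dimension is trivial.

\begin{lemma}
\label{lemma:Fano}
The group $G$ acts faithfully and biregularly on a Fano variety $X$ of
dimension $n$ with terminal singularities.
\end{lemma}

\begin{proof}
Regularize the action, take an equivariant resolution, and run the
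equivariant minimal model program (see \cite{BCHM}, \cite{Pr21}). This
gives a $G$-Mori fiber space $X\to Y$. The variety $Y$ is rationally
connected and $\dim(Y)<n$, so $G$ acts trivially on it. Thus $G$ acts
faithfully on a general fiber, which is rationally connected
by~\cite{Zh06}. By the choice of $n$, the variety $Y$ is a point.
\end{proof}

Fix such a variety $X$. Let $K_X$ be the divisor of the pull-back of a
non-zero rational top form on $X/G$. This divisor is $G$-invariant. For
$t\ge0$, we regard
$$
R_t=H^0\big(\O_X(-tK_X)\big)
$$
as a $G$-invariant subspace of the field $\C(X)$. Then $R_0=\C$ and
$R_tR_{t'}\subset R_{t+t'}$. If $t$ is large and divisible, then $R_t$
surjects onto the space of functions on a general orbit, so it contains
the regular representation of $G$. For a subgroup $H\subset G$, let
$\rk_H(R_t)$ be the dimension of the span of $R_t$ over the field of
invariants $\C(X)^H$. Here is our main estimate.

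\begin{theorem}
\label{theorem:key}
Let $H\subset G$ be a subgroup, let $t$ be a positive integer, and let
$Q\ge1$. Suppose that $H$ acts by scalars on a subspace
$P\subset R_{t-1}$ such that $\dim(P)\ge\dim(R_{t-1})/Q$. Then for
every positive integer $j$ one has
$$
\rk_H\big(R_{jt}\big)\le 2Q(17j)^n.
$$
\end{theorem}

The proof consists of two lemmas. Put
$$
b=\binom{5jn+n}{n}\le\big(e(5j+1)\big)^n\le(17j)^n.
$$
Vanishing to order at least $5jn$ at a smooth point imposes at most $b$
linear conditions on sections. If $\dim(R_{jt})<2b$, there is nothing
to prove. So we may use Section~\ref{section:centers} with $q=jt$,
$V=R_{jt}$ and $B=2b$. For a smooth point $x$, at most $b$ of the
numbers $a_i(\mathrm{ord}_x)$ are less than $5jn$. Hence
$S(\mathrm{ord}_x)\ge5jnb$. Since $A(\mathrm{ord}_x)=n$, we get
\begin{equation}
\label{equation:cost}
Bq\delta_x\le\frac{2t}{5}.
\end{equation}

Let $k\subset\C$ be a countable algebraically closed field over which
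$X$, $K_X$ and the action of $G$ are defined. Call a point of $X$
\emph{generic} if it lies on no proper subvariety defined over $k$.
Generic points are Zariski dense, and $\Aut(\C/k)$ permutes them
transitively. For $\sigma\in\Aut(\C/k)$ and $g\in G$, the construction
gives
$$
\delta_{\sigma(x)}=\delta_x,\qquad Z_{\sigma(x)}=\sigma(Z_x),\qquad
Z_{g(x)}=g(Z_x).
$$
In particular, neither $\delta_x$ nor $\dim(Z_x)$ depends on the
generic point $x$.

\begin{lemma}
\label{lemma:positive}
If $\dim(Z_x)>0$ for generic $x$, then $\rk_H(R_{jt})<2b$.
\end{lemma}

\begin{proof}
We first show that $Z_x$ contains the $G$-orbit of $x$. Let
$F\subset\C$ be the field generated over $k$ by the ratios of the Chow
coordinates of $Z_x$, taken in a projective embedding defined over~$k$.
An element of $\Aut(\C/k)$ preserves $Z_x$ if and only if it fixes $F$
pointwise. Every element fixing $x$ preserves $Z_x$, so that
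$F\subset k(x)$.

Choose a point $y\in Z_x$ that lies on no proper subvariety of $Z_x$
defined over $F$. A subvariety of $X$ defined over $k$ and containing
$y$ must contain $Z_x$, and hence $x$. So $y$ is generic. A valuation
with center $Z_x$ that computes $\delta_x$ also computes
$\delta_y=\delta_x$. Thus $Z_y\subset Z_x$, and comparing dimensions we
get $Z_y=Z_x$. It follows that $F\subset k(y)$. The transcendence
degree of $k(y)$ over $F$ equals $\dim(Z_x)>0$. Therefore the
transcendence degree of $F$ over $k$ is less than $n$.

Given $g\in G$, choose $\sigma\in\Aut(\C/k)$ with $\sigma(x)=g(x)$.
Under the identification $k(x)\cong k(X)$, the restriction of $\sigma$
to $k(x)$ is $g^*$. The field $\sigma(F)$ is the field of definition of
$\sigma(Z_x)=g(Z_x)$, and this is $F$, because $g$ is defined over $k$.
So $F$ is a $G$-invariant subfield of $k(X)$. After extending scalars
to $\C$, it gives a variety of dimension less than $n$ with a
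birational action of~$G$. This variety is dominated by $X$, so it is
rationally connected, and the action is trivial. Hence $\sigma$ fixes
$F$ pointwise. This means that $g(Z_x)=Z_x$, so that $g(x)\in Z_x$.

Now suppose that $f_1,\ldots,f_B\in V$ are linearly independent over
$\C(X)^H$. We may choose them in $k(X)$. By Galois theory, there are
$h_1,\ldots,h_B\in H$ with $\det(f_i\circ h_l)\ne0$. This determinant
does not vanish at the generic point $x$. So the points $h_l(x)\in Z_x$
impose $B$ independent conditions on $V$. On the other hand, let $v$
compute $\delta_x$ and have center $Z_x$. Then $a_B(v)>0$, so the
sections vanishing on $Z_x$ form a subspace of codimension less
than~$B$. This is a contradiction.
\end{proof}

\begin{lemma}
\label{lemma:point}
If $Z_x=\{x\}$ for generic $x$, then $\dim(R_l)\le b\dim(R_{t-1})$ for
$1\le l\le 2jt$.
\end{lemma}

\begin{proof}
Put $N=\dim(R_{t-1})\ge0$. Choose smooth points $x_1,\ldots,x_N$ such
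that no non-zero section of $\O_X(-(t-1)K_X)$ vanishes at all of them.
Suppose that $\dim(R_l)>bN$. Then there is a divisor $D\in|-lK_X|$ of
multiplicity at least $5jn$ at each $x_i$. Choose a generic point $x$
outside the support of $D$. By~\eqref{equation:cost} and
Lemma~\ref{lemma:isolated}, there is an effective $\Q$-divisor
$\Delta_1\sim_{\Q}-c_1K_X$ with $c_1<t/2$ whose multiplier ideal has an
isolated zero at $x$. Put
$$
\Delta=\Delta_1+\frac{1}{5j}D.
$$
Then $\Delta\sim_{\Q}-cK_X$ with $c<t/2+2t/5<t$. The zero locus of
$\J(\Delta)$ has $x$ as an isolated point. It also contains
$x_1,\ldots,x_N$, since $\mathrm{mult}_{x_i}(\Delta)\ge n$.

Let $\pi\colon\tilde X\to X$ be a resolution that is an isomorphism
over the smooth locus. Put $L=-\pi^*(K_X)$ and
$$
M=K_{\tilde X}+\lceil tL\rceil,\qquad
\tilde\Delta=\pi^*(\Delta)+\lceil tL\rceil-tL.
$$
The divisor $\lceil tL\rceil-tL$ is effective and exceptional, and
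$M-K_{\tilde X}-\tilde\Delta\sim_{\Q}(t-c)L$ is nef and big. By Nadel
vanishing (see \cite[Theorem~9.4.8]{La04}), we have
$H^1(\O_{\tilde X}(M)\otimes\J(\tilde\Delta))=0$. Hence some section of
$\O_{\tilde X}(M)$ is non-zero at $x$ and vanishes at
$x_1,\ldots,x_N$. Since $\pi_*(M)=-(t-1)K_X$, this contradicts the
choice of the points $x_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:key}]
By Lemma~\ref{lemma:positive}, we may assume that $Z_x=\{x\}$ for
generic $x$. Since $R_{jt}\ne0$, Lemma~\ref{lemma:point} shows that
$R_{t-1}\ne0$. Let $f_1,\ldots,f_\rho\in R_{jt}$ be linearly
independent over $\C(X)^H$. The ratio of two non-zero elements of $P$
is $H$-invariant. So the sum of the subspaces $f_iP$ of $R_{jt+t-1}$ is
direct. Applying Lemma~\ref{lemma:point} once more, we get
$$
\frac{\rho}{Q}\dim(R_{t-1})\le\dim(R_{jt+t-1})\le b\dim(R_{t-1}),
$$
so that $\rho\le Qb$.
\end{proof}

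It is enough to prove Theorems~\ref{theorem:alternating},
\ref{theorem:representation} and~\ref{theorem:Lie} for varieties of the
smallest possible dimension, so Theorem~\ref{theorem:key} is available
in all three cases.

\begin{proof}[Proof of Theorem~\ref{theorem:representation}]
Let $t\ge1$ be the smallest integer such that $G$ acts non-trivially on
$R_t$. Let $U\subset R_t$ be a non-trivial irreducible
subrepresentation. It is faithful, since $G$ is simple. The
representation $U\otimes_{\C}\C(X)^G$ is irreducible over $\C(X)^G$, so
the multiplication map embeds it into $\C(X)$. Thus
$\dim(U)\le\rk_G(R_t)$. It remains to use Theorem~\ref{theorem:key}
with $H=G$ and $Q=j=1$.
\end{proof}

\section{Groups of Lie type}
\label{section:Lie}

For groups of bounded Lie rank, Theorem~\ref{theorem:Lie} follows from
Theorem~\ref{theorem:representation}. The remaining groups are handled
by

\begin{lemma}
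\label{lemma:PSL}
Let $a\ge2$, and suppose that $G=\PSL_{2a+1}(\F_q)$ acts faithfully by
birational selfmaps on a rationally connected variety of dimension $n$.
Then $q^{a^2/4}\le8\cdot51^n$.
\end{lemma}

\begin{proof}
We may assume that $n$ is minimal, and use the notation of
Section~\ref{section:rings}. Consider block matrices with blocks of
sizes $a$, $a$ and $1$. Let $H\subset G$ be the image of the group of
matrices that differ from the identity only in the block $(1,2)$. Then
$H$ is the additive group of $a\times a$ matrices over $\F_q$. The
trace pairing identifies its characters with $a\times a$ matrices as
well. The block diagonal matrices normalize $H$ and act on it through
the whole group $\GL_a(\F_q)\times\GL_a(\F_q)$. So any two characters
of the same rank are conjugate.

Let $\Omega_t$ be the set of characters of $H$ that occur in $R_t$. It
is stable under this conjugation. Multiplying eigenvectors, we see that
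$\Omega_t+\Omega_{t'}\subset\Omega_{t+t'}$. Let $t\ge1$ be the smallest
integer such that $\Omega_t$ contains a matrix of some rank
$\rho\ge a/4$. Every matrix in $\Omega_{t-1}$ factors through a space
of dimension $\lfloor a/4\rfloor$. Thus $|\Omega_{t-1}|\le q^{a^2/2}$,
and the hypothesis of Theorem~\ref{theorem:key} holds with
$Q=q^{a^2/2}$.

Let $j$ be the smallest integer such that $r=j\rho>a/2$. Then $j\le3$
and $r\le a$. A matrix of rank $r$ is a sum of $j$ matrices of rank
$\rho$, so it lies in $\Omega_{jt}$. Counting only those whose upper
left $r\times r$ block is invertible, we get
$$
|\Omega_{jt}|\ge|\GL_r(\F_q)|\,q^{2r(a-r)}\ge
\frac{q^{r(2a-r)}}{4}\ge\frac{q^{3a^2/4}}{4}.
$$
Eigenvectors with distinct characters are linearly independent over
$\C(X)^H$. So Theorem~\ref{theorem:key} gives
$q^{3a^2/4}/4\le2q^{a^2/2}\cdot51^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:Lie}]
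We may ignore finitely many groups. By the classification, we may then
assume that $G$ is of Lie type over $\F_q$.

Suppose that $G$ is classical, and that its natural module has
dimension $d\ge12$. Let $a$ be the largest integer with
$2a+1\le(d-2)/2$. Then $a\ge2$ and $d\le8a$. The Witt index of the
natural module, if it carries a form, is at least $(d-2)/2$. Hence a
parabolic subgroup of $G$ has a subquotient $\Gamma/\Gamma'$ isomorphic
to $\PSL_{2a+1}(\F_q)$, or to $\PSL_{2a+1}(\F_{q^2})$ in the unitary
case. This subquotient acts faithfully on $\C(X)^{\Gamma'}$, which is
the function field of a rationally connected variety of dimension $n$.
By Lemma~\ref{lemma:PSL}, we have
$$
|G|\le q^{2d^2}\le q^{128a^2}\le\big(8\cdot51^n\big)^{512}.
$$

In all other cases $|G|\le q^{248}$. By~\cite{LS74}, with finitely many
exceptions a non-trivial complex representation of $G$ has dimension at
least $(q-1)/2$. Thus $q\le4\cdot17^n+1$ by
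Theorem~\ref{theorem:representation}.
\end{proof}

\section{Alternating groups}
\label{section:alternating}

To prove Theorem~\ref{theorem:alternating}, we need a lower bound to
play against Theorem~\ref{theorem:key}. It rests on four elementary
lemmas. The standard facts on symmetric groups used below can be found
in~\cite{FH91}.

For a Young diagram $\lambda$ with $m$ boxes, let $[\lambda]$ be the
corresponding irreducible representation of $\SS_m$, over any field
containing $\C$. Denote the lengths of the rows of $\lambda$ by
$\lambda_i$, and the lengths of its columns by $\lambda'_i$. Put
$w(\lambda)=\max(\lambda_1,\lambda_1')$. For $p\in\{2,3\}$, let
$\theta_p(\lambda)$ be the trace of a $p$-cycle on $[\lambda]$ divided
by $\dim[\lambda]$. The formulas of Frobenius read
\begin{equation}
\label{equation:Frobenius}
\theta_2(\lambda)=
\frac{\sum_i\lambda_i^2-\sum_i(\lambda_i')^2}{m(m-1)},\qquad
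\theta_3(\lambda)=
\frac{\sum_{(i,j)\in\lambda}(j-i)^2-\binom{m}{2}}{2\binom{m}{3}}.
\end{equation}
They follow by evaluating on $[\lambda]$ the sum of the Jucys--Murphy
elements and the sum of their squares (see~\cite{OV96}). Let
$E_{p,r}\subset\SS_m$ be a subgroup generated by $r$ disjoint
$p$-cycles. It is unique up to conjugation.

\begin{lemma}
\label{lemma:all-characters}
Let $p\in\{2,3\}$. If $m-w(\lambda)\ge pr+2$, then $[\lambda]$ contains
every character of $E_{p,r}$.
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. If $r\ge1$, then
$m\ge5$ and $\A_m$ acts faithfully on $[\lambda]$. So every $p$-th root
of unity is an eigenvalue of a $p$-cycle. This is clear for $p=2$, and
for $p=3$ it follows from the character table of $\A_5$. Each
eigenspace is a representation of $\SS_{m-p}$. The diagrams of its
constituents are obtained from $\lambda$ by deleting $p$ boxes, so they
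satisfy the hypothesis for $r-1$.
\end{proof}

\begin{lemma}
\label{lemma:bias}
Let $p\in\{2,3\}$, $pr\le m$ and $\theta>0$. Suppose that
$\theta_p(\mu)\ge\theta$ for every diagram $\mu$ obtained from
$\lambda$ by deleting at most $p(r-1)$ boxes. Then
$$
\dim[\lambda]^{E_{p,r}}\ge\Big(\frac{1+\theta}{p}\Big)^r\dim[\lambda].
$$
\end{lemma}

\begin{proof}
The invariants of one $p$-cycle have dimension
$(1+(p-1)\theta_p(\lambda))\dim[\lambda]/p$. They form a representation
of $\SS_{m-p}$, and we apply induction to each of its constituents.
\end{proof}

\begin{lemma}
\label{lemma:hook}
If $u$ boxes of $\lambda$ lie outside the union of the first $s$ rows
and the first $s$ columns, then $\dim[\lambda]\ge(2e)^{-m}s^u$.
\end{lemma}

\begin{proof}
The hook length of the box $(i,j)$ is at most
$\lambda_i+\lambda_j'\le 2m/\min(i,j)$. Now use the hook length formula
and the inequality $m!\ge(m/e)^m$.
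\end{proof}

Let $\C\subset F\subset L$ be fields. For finite-dimensional
$F$-subspaces $U$ and $W$ of $L$, let $UW$ be the span of the products
of their elements, and define the powers $W^j$ accordingly. Dimensions
of such subspaces are taken over $F$.

\begin{lemma}
\label{lemma:product}
Let a finite abelian group $E$ act on $L$ by $F$-automorphisms
preserving $U$ and $W$. Suppose that $W$ contains every character of
$E$. Then $\dim(UW)\ge|E|\dim(U_\chi)$ for every eigenspace
$U_\chi\subset U$ of $E$.
\end{lemma}

\begin{proof}
For each character $\psi$, choose a non-zero eigenvector
$f_\psi\in W$. The subspaces $f_\psi U_\chi$ have the same dimension as
$U_\chi$, and they lie in distinct eigenspaces.
\end{proof}

Thus an eigenspace of $U$ that is larger than average forces $U$ to
grow when it is multiplied by~$W$. By~\eqref{equation:Frobenius}, small
representations of $\SS_m$ have such eigenspaces. For transpositions
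the contributions of rows and columns may cancel, so we first use
$3$-cycles to get into a situation where only one of the two matters.

\begin{theorem}
\label{theorem:growth}
Let $0<\eta<1/10$, $\gamma>0$ and $C\ge1$. Then the following holds for
all $m$ that are large enough in terms of $\eta$, $\gamma$ and $C$. Let
$\SS_m$ act on $L$ by $F$-automorphisms. Let $W\subset L$ be a
finite-dimensional invariant $F$-subspace that contains every character
of $E_{3,r}$ for some $r\ge\gamma m$. Then
$\dim(W^j)>C^mj^{(1-5\eta)m}$ for some $j\ge1$.
\end{theorem}

\begin{proof}
Suppose that
\begin{equation}
\label{equation:slow}
\dim(W^j)\le C^mj^{(1-5\eta)m}
\end{equation}
for every $j\ge1$. We may assume that $\gamma\le\eta^2/6$. The integers
$J$, $T$, $s$ and $N$ chosen below depend only on $\eta$, $\gamma$ and
$C$, and we assume that $m$ is large compared to all of them.

\emph{Step 1: a constituent with short rows and columns.} Put
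$r_1=\lfloor\gamma m\rfloor$ and $\theta=\eta^6/10$. Choose $J$ such
that $(1+\theta)^{\gamma J/2}>C(J+1)$. We claim that for some
$j_0\le J$ the space $W^{j_0}$ has a constituent $[\lambda]$ with
$w(\lambda)\le\eta^2m$.

Suppose not. If $w(\lambda)>\eta^2m$, then a diagram $\mu$ obtained
from $\lambda$ by deleting at most $3r_1$ boxes has a row or a column
of length at least $\eta^2m/2$. By~\eqref{equation:Frobenius}, we have
$$
\theta_3(\mu)\ge\frac{\eta^6}{8}-O\Big(\frac1m\Big)\ge\theta.
$$
So Lemmas~\ref{lemma:bias} and~\ref{lemma:product}, applied to
$E_{3,r_1}$, give $\dim(W^{j+1})\ge(1+\theta)^{r_1}\dim(W^j)$ for all
$j\le J$. Then $\dim(W^{J+1})>C^m(J+1)^m$, which
contradicts~\eqref{equation:slow}. This proves the claim. We fix such
$j_0$ and $\lambda$.

\emph{Step 2: separating rows from columns.} Choose $T$ such that
$T^\eta>2eCJ$. Since $\dim[\lambda]\le(CJ)^m$, Lemma~\ref{lemma:hook}
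shows that fewer than $\eta m$ boxes of $\lambda$ lie outside the first
$T$ rows and the first $T$ columns. Let $\mu$ be the diagram formed by
the first $T$ rows of $\lambda$. Let $\nu$ be the diagram formed by the
remaining boxes of the first $T$ columns. By the branching rule and the
Littlewood--Richardson rule, the restriction of $[\lambda]$ to
$\SS_{|\mu|}\times\SS_{|\nu|}$ contains $[\mu]\boxtimes[\nu]$.

At most one of these two diagrams has fewer than $\eta m$ boxes. If
there is one, we discard it. We are left with a subgroup
$\Gamma=\prod_i\SS_{m_i}$ of $\SS_m$ with one or two factors, and with
a $\Gamma$-invariant subspace
$$
U\cong\boxtimes_i\big[\mu^{(i)}\big]\subset W^{j_0}.
$$
Here $m_i\ge\eta m$ and $\sum_im_i\ge(1-2\eta)m$. Each diagram
$\mu^{(i)}$ has at most $T$ rows or at most $T$ columns, and
$w(\mu^{(i)})\le\eta^2m$.

Put $r_2=\lfloor\eta^2m/4\rfloor$, and let $E_i$ be the subgroup
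$E_{2,r_2}$ of $\SS_{m_i}$. By Lemma~\ref{lemma:all-characters}, the
space $U$ contains every character of $E_i$. By Schur--Weyl duality,
the diagrams with at most $d$ rows are exactly those that occur in
$(F^d)^{\otimes m_i}$. Tensoring with the sign character transposes a
diagram. Since $U^j$ is a quotient of $U^{\otimes j}$, we conclude that
every constituent of $U^j$ with respect to $\SS_{m_i}$ has at most
$T^j$ rows or at most $T^j$ columns.

\emph{Step 3: growth of the powers of $U$.} Put $c=\eta^6/100$. Choose
an integer $s\ge2$ so large that the number
$N=1+\lceil s\log(s)/c\rceil$ satisfies
$2eC(JN)^{1-5\eta}<s^{1-4\eta}$. Since $U^j\subset W^{j_0j}$, it
follows from~\eqref{equation:slow} that
\begin{equation}
\label{equation:U-small}
\dim(U^j)<(2e)^{-m}s^{(1-4\eta)m}
\end{equation}
for all $j\le N$.

Let $\boxtimes_i[\xi^{(i)}]$ be a constituent of $U^j$, where $j\le N$.
Then for some $i$ more than $2\eta m_i$ boxes of $\xi^{(i)}$ lie in the
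union of its first $s$ rows and first $s$ columns. Indeed, otherwise
Lemma~\ref{lemma:hook} would bound the dimension of this constituent
from below by $(2e)^{-m}s^{(1-2\eta)^2m}$, contrary
to~\eqref{equation:U-small}.

Suppose that this diagram $\xi^{(i)}$ has at most $T^N$ rows. Its first
$s$ columns contain at most $sT^N$ boxes, so its first $s$ rows contain
at least $\eta^2m$ boxes. If $\zeta$ is obtained from $\xi^{(i)}$ by
deleting at most $2r_2$ boxes, then the first $s$ rows of $\zeta$
contain at least $\eta^2m/2$ boxes. By~\eqref{equation:Frobenius} and
the Cauchy--Schwarz inequality, we get
$$
\theta_2(\zeta)\ge\frac{\eta^4}{4s}-\frac{T^N}{m}\ge\frac{\eta^4}{5s}.
$$
By Lemma~\ref{lemma:bias}, the $E_i$-invariants make up a fraction at
least $2^{-r_2}(1+\eta^4/(5s))^{r_2}$ of the dimension of our
constituent. If instead $\xi^{(i)}$ has at most $T^N$ columns, we apply
this argument to its transpose. It gives the same bound for the
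eigenspace on which $E_i$ acts by the sign character.

So to each irreducible summand of $U^j$ we have assigned an index $i$
and one of two characters of $E_i$. There are at most four
possibilities, and one of them accounts for at least a quarter of the
dimension of $U^j$. Lemma~\ref{lemma:product} now gives
$$
\dim(U^{j+1})\ge\frac14\Big(1+\frac{\eta^4}{5s}\Big)^{r_2}\dim(U^j)
\ge e^{cm/s}\dim(U^j)
$$
for all $j\le N$. Therefore $\dim(U^N)\ge e^{cm(N-1)/s}\ge s^m$, which
contradicts~\eqref{equation:U-small}.
\end{proof}

In the final argument we embed $\SS_{l-2}$ into $\A_l$ in the usual
way, multiplying each odd permutation by the transposition of the last
two letters.

\begin{proof}[Proof of Theorem~\ref{theorem:alternating}]
We may assume that $\epsilon<1$. Put $G=\A_m$, and use the notation of
Section~\ref{section:rings}. Suppose that $m$ is large and
$n\le(1-\epsilon)m$. Put
$$
r=\Big\lfloor\frac{\epsilon m}{8}\Big\rfloor,\qquad l=m-3r-3,\qquad
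m'=l-2.
$$
Then $m'\ge(1-\epsilon/2)m\ge3r$ and $n\le(1-\epsilon/2)m'$. Let
$E=E_{3,r}$ act on the first $3r$ letters. Let $t$ be the smallest
integer such that $R_t$ contains every character of $E$. It exists
because some $R_t$ contains the regular representation of $G$, and it
is positive because $R_0=\C$.

Consider $R_{t-1}$ as a representation of $\SS_{m-2}\subset G$. By
Lemma~\ref{lemma:all-characters} and the choice of $t$, each of its
constituents $[\lambda]$ satisfies $m-2-w(\lambda)\le3r+1$. This means
that $w(\lambda)\ge l$. By the branching rule, such a constituent has a
non-zero vector fixed by $\A_l$. Hence $R_{t-1}$ is spanned by the
spaces of invariants of the conjugates of $\A_l$. There are at most
$2^m$ conjugates, so
$$
\dim\big(R_{t-1}^{\A_l}\big)\ge2^{-m}\dim(R_{t-1}).
$$
Thus Theorem~\ref{theorem:key} applies to the subgroup
$H=\SS_{m'}\subset\A_l$ with $Q=2^m$.

Put $L=\C(X)$ and $F=\C(X)^H$, and let $W$ be the span of $R_t$ over
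$F$. Then $W$ is $H$-invariant, and it contains every character of
$E\subset H$. The space $W^j$ lies in the span of $R_{jt}$. Since
$m+1\le3m'$, we obtain
$$
\dim(W^j)\le2^{m+1}(17j)^n\le136^{m'}j^{(1-\epsilon/2)m'}
$$
for every $j\ge1$. For large $m$ this contradicts
Theorem~\ref{theorem:growth}, applied to $\SS_{m'}$ with
$\eta=\epsilon/10$, $\gamma=\epsilon/9$ and $C=136$.
\end{proof}

\end{document}
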